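\documentclass[10pt]{amsart}

\usepackage{enumerate,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathscr{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\inter}{int}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Approximation of mappings with nonnegative Jacobian]{Approximation of Planar Sobolev Mappings with Nonnegative Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Omega\subset\C$ be a bounded Lipschitz domain and $2\le p<\infty$. We prove that every mapping in $\W^{1,p}(\Omega,\C)$ with nonnegative Jacobian is a strong limit of smooth mappings, and of piecewise affine mappings, with nonnegative Jacobian. This settles the planar Ball--Evans approximation problem when injectivity is replaced by the sign of the Jacobian. In simply connected domains we also determine the closure of the piecewise affine mappings with positive Jacobian. It contains every mapping in $\W^{1,p}$ whose Jacobian is positive almost everywhere. For $1\le p<2$ the sign of the Jacobian no longer suffices, and we find the homotopy condition that takes its place.
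\end{abstract}

\maketitle

\section{Introduction}

In this paper $\Omega$ is a bounded Lipschitz domain in $\C\simeq\R^2$. We study Sobolev mappings $f\in\W^{1,p}(\Omega,\C)$ that satisfy
\[
J_f(z)=\det Df(z)\ge 0\qquad\text{for almost every } z=x+iy\in\Omega .
\]
Mollification does not preserve this inequality, because the matrices with nonnegative determinant do not form a convex set. We show that for $p\ge2$ there is nevertheless a smooth approximation that does. A mapping is called \emph{piecewise affine} on $\overline\Omega$ if it is continuous and affine on each triangle of a finite triangulation of a polygonal neighborhood of $\overline\Omega$.

\begin{theorem}\label{Main}
Let $2\le p<\infty$, and let $f\in\W^{1,p}(\Omega,\C)$ satisfy $J_f\ge0$ almost everywhere. Then:
\begin{enumerate}[(a)]
\item there exist $f_k\in\mathscr C^\infty(\overline\Omega,\C)$ with $J_{f_k}\ge0$ that converge to $f$ strongly in $\W^{1,p}(\Omega)$;
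\item if $f$ is continuous on $\overline\Omega$, the convergence can be made uniform as well;
\item if $J_f=0$ almost everywhere, one can also arrange that $J_{f_k}\equiv0$.
\end{enumerate}
The same holds with piecewise affine mappings in place of smooth ones.
\end{theorem}

The mapping $f$ may branch, may crush open sets onto curves and, when $p=2$, may be discontinuous. No boundary values are prescribed for the $f_k$.

Approximation under a constraint of this kind is the subject of the Ball--Evans problem~\cite{Ba,Ba2}, which arose in nonlinear elasticity; see~\cite{He} for a survey. For planar homeomorphisms it was solved by Iwaniec, Kovalev and Onninen~\cite{IKO1,IKO2} when $p>1$, and by Hencl and Pratelli~\cite{HP} when $p=1$. Approximation up to the boundary was obtained in~\cite{IKO3}. Iwaniec and Onninen~\cite{IO1,IO2} and De Philippis and Pratelli~\cite{DPP} went on to monotone mappings and weak limits of homeomorphisms, and a solution for three-dimensional homeomorphisms is given in the recent preprints~\cite{OA}. All these theorems start from a homeomorphism or a limit of homeomorphisms.

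Much less is known without injectivity. Radchenko~\cite{Ra} studied the approximation of continuous mappings by smooth ones with nonnegative Jacobian. Goldstein and Haj\l asz~\cite{GH} proved that a locally Lipschitz mapping of rank at most one, on a simply connected domain of any dimension, is a locally uniform limit of smooth mappings of rank at most one. These results are not about convergence of derivatives. Haj\l asz and Mal\'y~\cite{HM} approximated Sobolev mappings together with nonlinear expressions in the gradient, by mappings that are more regular but need not be smooth. To our knowledge Theorem~\ref{Main}(a) was open for every $p$, even for Lipschitz $f$.

In elasticity one wants the strict inequality. Call a continuous function on $\Omega$ \emph{monotone in the sense of Lebesgue} if, for each open $D\Subset\Omega$, its maximum and minimum over $\overline D$ are attained on $\partial D$.

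\begin{theorem}\label{Strict}
Let $\Omega$ be simply connected and $2\le p<\infty$. A mapping $f\in\W^{1,p}(\Omega,\C)$ is a strong limit of piecewise affine mappings with positive Jacobian on every triangle if and only if $J_f\ge0$ almost everywhere and both coordinates of $f$ are continuous and monotone in the sense of Lebesgue.
\end{theorem}

Suppose that $f\in\W^{1,2}$ has finite distortion, that is, $J_f\ge0$ and $Df=0$ almost everywhere on $\{J_f=0\}$. By a theorem of Vodop'yanov and Gol'dshtein~\cite{VG}, see also~\cite[Chapter 2]{HK}, its coordinates are continuous and monotone in the sense of Lebesgue. This gives the following.

\begin{corollary}\label{Cor}
Let $\Omega$ be simply connected and $2\le p<\infty$. Every $f\in\W^{1,p}(\Omega,\C)$ of finite distortion, in particular every $f$ with $J_f>0$ almost everywhere, is a strong limit of piecewise affine mappings with positive Jacobian.
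\end{corollary}

For $p<2$ the pointwise Jacobian carries little topological information, see~\cite{KRW}. Its role is taken by a condition on the images of small squares, which we call \emph{loop-positivity} (Definition~\ref{Pos}).

\begin{theorem}\label{All}
Let $1\le p<\infty$ and $f\in\W^{1,p}(\Omega,\C)$. The following are equivalent:
\begin{enumerate}[(i)]
\item $f$ is a strong limit of mappings in $\mathscr C^\infty(\overline\Omega,\C)$ with nonnegative Jacobian;
\item $f$ is a weak limit of a sequence of such mappings;
\item $f$ is loop-positive.
\end{enumerate}
\end{theorem}

The plan of the proof comes from~\cite{IKO3}. There the mapping is replaced, piece by piece, with harmonic mappings onto convex cells, which preserve orientation by the Rad\'o--Kneser--Choquet theorem. Strong convergence follows from weak convergence and control of the energy, and degeneracy is removed by adding a small strictly increasing term. The Rad\'o--Kneser--Choquet theorem does not apply when the image has several sheets. We therefore unfold the image into a complex of nonpositive curvature, which serves as the convex cell, and use replacements that are harmonic in one variable, that is, geodesic. The small increasing term returns in the proof of Theorem~\ref{Strict}.

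Several other ideas are borrowed. Filling a cell by shortest paths is due to Hencl and Pratelli~\cite{HP}, and grids in both the domain and the target are used in~\cite{HP,DPP}. The unfolding is a polyhedral relative of the factorization through trees in~\cite{WY,GH} and of the nonpositive curvature of saddle and metric-minimizing discs, see~\cite{PS}. We also use the projection of Federer and Fleming~\cite{FF} and the opening of maps of Brezis and Li~\cite{BL}.

\begin{question}
Does Theorem~\ref{Main} hold for mappings of $\R^n$, $n\ge3$, when $p\ge n$?
\end{question}

\begin{question}
Is simple connectivity needed in Corollary~\ref{Cor}?
\end{question}

\section{Preliminaries}

For $\xi,\zeta\in\C$ we write $\det(\xi,\zeta)=\operatorname{Im}(\bar\xi\zeta)$. Lengths are lengths of parametrized paths. Boundaries are oriented counterclockwise.

\subsection{Positive Loops}

\begin{definition}\label{Pos}
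Let $Q$ be a closed square, $\gamma\colon\partial Q\to\C$ a continuous loop, and $Z$ a finite set disjoint from its image. A \emph{meridian} is a small counterclockwise circle around one point of $Z$. We call $\gamma$ \emph{$Z$-positive} if it is freely homotopic in $\C\setminus Z$ to a product, possibly empty, of conjugates of meridians. We call $\gamma$ \emph{positive} if it is $Z$-positive for every such $Z$.

A mapping $f\in\W^{1,1}(\Omega,\C)$ is \emph{loop-positive} if, for every $\delta>0$ and almost every $a\in\C$ with $Q=a+[0,\delta]^2\subset\Omega$, its trace on $\partial Q$ is a positive loop. (The trace is absolutely continuous for almost every $a$.)
\end{definition}

Equivalently, $\gamma$ is $Z$-positive if it extends to a continuous map
\begin{equation}\label{holes}
Q\setminus\bigcup_{j=1}^n\inter D_j\longrightarrow\C\setminus Z
\end{equation}
that takes each $\partial D_j$ to a meridian. Here the $D_j$ are disjoint closed topological discs in $\inter Q$, and they can be taken to be squares. The number of meridians around $z\in Z$ equals the winding number of $\gamma$ about $z$.

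Since $Z$-positivity is invariant under homotopy in $\C\setminus Z$, a uniform limit of positive loops is positive. Positivity is also preserved by orientation preserving homeomorphisms of $\C$.

\begin{lemma}\label{loops}
\begin{enumerate}[(a)]
\item If $f\in\W^{1,2}(\Omega,\C)$ and $J_f\ge0$ almost everywhere, then $f$ is loop-positive. If $J_f=0$ almost everywhere, then for almost every square of a given size all winding numbers of $f|_{\partial Q}$ vanish.
\item A weak limit in $\W^{1,1}(\Omega,\C)$ of a sequence of loop-positive mappings is loop-positive.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take smooth $h_k\to f$ with $\sum_k\|h_k-f\|_{\W^{1,2}}<\infty$. By Fubini's theorem, $h_k\to f$ uniformly on $\partial Q$ for almost every square $Q$ of side $\delta$. Fix such a $Q$ and a finite set $Z$ disjoint from $f(\partial Q)$. Surround the points $z\in Z$ by disjoint closed discs $B_z$ that miss $f(\partial Q)$. For large $k$ the loops $h_k|_{\partial Q}$ and $f|_{\partial Q}$ are homotopic outside these discs. Since $J_{h_k}\to J_f$ in $L^1$, we also have, for large $k$,
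\[
\big|h_k(Q\cap\{J_{h_k}<0\})\big|\le\iint_Q \max(-J_{h_k},0)<\min_z|B_z| .
\]
By Sard's theorem there is a regular value $z'\in\inter B_z$ of $h_k$ such that $J_{h_k}>0$ at each of its finitely many preimages in $Q$. Let $Z'$ be the set of these values. Removing small neighborhoods of the preimages gives a map~\eqref{holes}. Hence $h_k|_{\partial Q}$, and with it $f|_{\partial Q}$, is $Z'$-positive. A homeomorphism supported in $\bigcup B_z$ takes $Z'$ to $Z$, so $f|_{\partial Q}$ is $Z$-positive. If $J_f=0$, apply this to both $f$ and $\bar f$.

(b) Let $h_k\rightharpoonup f$. The gradients are equiintegrable, so $\sup_k\iint\Psi(|Dh_k|)<\infty$ for some superlinear $\Psi$. Passing to a subsequence, we may assume $\sum_k\|h_k-f\|_{L^1}<\infty$. By the theorems of Fubini and Fatou, for almost every square of side $\delta$ all the loops $h_k|_{\partial Q}$ are positive, they converge to $f$ in $L^1(\partial Q)$, and $\liminf_k\int_{\partial Q}\Psi(|Dh_k|)<\infty$. A subsequence of these loops is then equicontinuous, and so converges uniformly.
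\end{proof}

Part (a) fails for every $p<2$, and winding numbers do not detect the failure. Let $\gamma$ be a Lipschitz parametrization of the commutator of two externally tangent circles, and put $f(z)=\gamma(z/|z|)$ in the unit disc. Then $f\in\W^{1,p}$ for $p<2$, $J_f=0$ almost everywhere, and all winding numbers vanish. Let $Z$ consist of the two centers. A $Z$-positive loop with zero winding numbers is null-homotopic in $\C\setminus Z$, and $\gamma$ is not. Thus $f$ is not loop-positive.

\subsection{Strong Convergence}

\begin{lemma}\label{strong}
Let $U$ be a bounded open set, $1\le p<\infty$, and $f,g_k\in\W^{1,p}(U,\C)$ with $g_k\to f$ in $L^p$. Suppose that $|\partial_xg_k|\le M_k$ and $|\partial_yg_k|\le N_k$, where $M_k\to|f_x|$ and $N_k\to|f_y|$ in $L^p$. Then $g_k\to f$ in $\W^{1,p}(U)$.
\end{lemma}

\begin{proof}
The functions $\xi_k=\partial_xg_k$ are equiintegrable, so they converge to $f_x$ weakly in $L^1$. Put $u=f_x/|f_x|$, with $u=0$ where $f_x=0$. The nonnegative functions $M_k-\langle\xi_k,u\rangle$ have integrals tending to zero, and
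\[
|\xi_k-M_ku|^2\le2M_k\big(M_k-\langle\xi_k,u\rangle\big).
\]
Hence $\xi_k\to f_x$ in measure, and in $L^p$ by Vitali's theorem. The same argument applies to $\partial_yg_k$.
\end{proof}

\subsection{Piecewise Affine Mappings}\label{PL}

We use four standard facts, see~\cite{RS} and, for (P2),~\cite{Ze}.
\begin{enumerate}[(P1)]
\item A piecewise affine map between compact polyhedra is simplicial for suitable triangulations.
\item A continuous map between compact polyhedra that is piecewise affine on a subpolyhedron is homotopic, relative to it, to a piecewise affine map.
\item A closed polygonal Jordan domain is piecewise affinely homeomorphic to a square.
\item Let $K$ be a full subcomplex of a triangulated closed polygonal Jordan domain, and $0<\theta<1$. The set where the barycentric coordinates of the vertices of $K$ sum to at least $1-\theta$ is a compact surface with boundary that deformation retracts onto $K$.
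\end{enumerate}

Let $g$ be a simplicial map from a closed polygonal Jordan domain $P$ into a triangulated part of $\C$, with $J_g\ge0$. Call a triangle of $P$ \emph{regular} if $J_g>0$ on it, and \emph{flat} if it is mapped onto an edge. The remaining triangles are mapped to vertices.

Fix a directed edge $\tau$ of the target, and direct the edges mapped onto $\tau$ accordingly. A flat triangle over $\tau$ has exactly two such sides, and it lies to the left of one and to the right of the other. So the edges and triangles mapped onto $\tau$ fall into maximal \emph{chains}
\begin{equation}\label{chain}
e_0,\,t_1,\,e_1,\dots,\,t_n,\,e_n\qquad(n\ge0),
\end{equation}
where $t_j$ lies to the left of $e_{j-1}$ and to the right of $e_j$. A chain is \emph{closed} if $n\ge1$ and $e_n=e_0$. Otherwise, to the right of $e_0$ lies either the exterior of $P$ or a regular triangle, whose image is to the right of $\tau$. The corresponding statement holds to the left of $e_n$.

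\begin{lemma}\label{smooth}
Let $g$ be piecewise affine on $\overline\Omega$ with $J_g\ge0$. Then $g$ is a limit, uniformly and in $\W^{1,p}(\Omega)$ for all $p<\infty$, of mappings in $\mathscr C^\infty(\overline\Omega,\C)$ with nonnegative Jacobian. If $J_g=0$, their Jacobians vanish.
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing function $\lambda$ with $\lambda=0$ on $[-1,1]$ and $\lambda(t)=t$ for $|t|\ge2$. Put $\lambda_\eta(t)=\eta\lambda(t/\eta)$. In the disc of small radius $2\eta$ about each vertex $v$, replace $g$ by
\[
g_1(v+re^{i\vartheta})=g(v+\lambda_\eta(r)e^{i\vartheta}),
\]
and let $g_1=g$ elsewhere. Then $g_1$ is smooth on each closed triangle and constant within distance $\eta$ of each vertex.

For each interior edge choose Cartesian coordinates in which it is $[0,L]\times\{0\}$. In the rectangle $\eta/2\le x\le L-\eta/2$, $|y|\le2\eta'$, replace $g_1$ by $g_1(x,\lambda_{\eta'}(y))$. If $\eta'\ll\eta$, these rectangles are disjoint and $g_1$ is constant near their short sides. The resulting map is therefore smooth near $\overline\Omega$. By the chain rule its Jacobian is nonnegative, and zero if $J_g=0$. Its gradient is bounded independently of $\eta$, it is uniformly close to $g$, and it equals $g$ outside a set whose area tends to zero with $\eta$.
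\end{proof}

\subsection{Complexes of Nonpositive Curvature}\label{CAT}

Let $X$ be a finite simply connected complex of Euclidean triangles and segments, with its length metric. If every injective loop in the link of every vertex has length at least $2\pi$, then $X$ is a $\mathrm{CAT}(0)$ space~\cite[II.5.4, II.5.6]{BH}.

In a $\mathrm{CAT}(0)$ space geodesics are unique and depend continuously on their endpoints. The distance between two geodesics of constant speed is a convex function of the parameter~\cite[II.1.4, II.2.2]{BH}. Comparison with a Euclidean triangle shows that, for any point $q$ and any geodesic $\sigma\colon[0,1]\to X$ of constant speed $D$,
\begin{equation}\label{CN}
\dist(q,\sigma(s))^2\le(1-s)\dist(q,\sigma(0))^2+s\dist(q,\sigma(1))^2-s(1-s)D^2 .
\end{equation}

\begin{lemma}\label{width}
For $j=1,2$, let $\alpha_j\colon[0,1]\to X$ be an $a_j$-Lipschitz path in a $\mathrm{CAT}(0)$ space whose endpoints are at distance at least $c_j\ge0$. If $\dist(\alpha_1(s),\alpha_2(s))\le b$ for $s=0$ and $s=1$, then for all $s$
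\[
\dist(\alpha_1(s),\alpha_2(s))\le b+\tfrac12\sqrt{a_1^2-c_1^2}+\tfrac12\sqrt{a_2^2-c_2^2}\,.
\]
\end{lemma}

\begin{proof}
Let $\sigma_j$ be the geodesic with the same endpoints as $\alpha_j$. Inequality~\eqref{CN} with $q=\alpha_j(s)$ gives $\dist(\alpha_j(s),\sigma_j(s))^2\le s(1-s)(a_j^2-c_j^2)$. By convexity, $\dist(\sigma_1(s),\sigma_2(s))\le b$.
\end{proof}

\section{Proof of Theorems \ref{Main} and \ref{All}}

Both theorems follow from an interior statement.

\begin{proposition}\label{propo}
Let $1\le p<\infty$, let $f\in\W^{1,p}(\Omega,\C)$ be loop-positive, and let $U\Subset\Omega$ be open. Then there exist mappings $g_k$, piecewise affine on $\overline U$ with $J_{g_k}\ge0$, that converge to $f$ in $\W^{1,p}(U)$. When $p\ge2$, we may take $J_{g_k}=0$ if $J_f=0$ almost everywhere, and the convergence is uniform on $\overline U$ if $f$ is continuous in $\Omega$.
\end{proposition}

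We first deduce the theorems. Since $\partial\Omega$ is Lipschitz, a partition of unity produces a compactly supported vector field $\Theta$ that points uniformly into $\Omega$ along $\partial\Omega$. After a uniform approximation we may take $\Theta$ piecewise affine. For small $t>0$ the map
\begin{equation}\label{push}
\Phi_t=\mathrm{id}+t\,\Theta
\end{equation}
is an orientation preserving piecewise affine homeomorphism of $\C$ with $\Phi_t(\overline\Omega)\subset\Omega$. As $t\to0$ we have $f\circ\Phi_t\to f$ in $\W^{1,p}(\Omega)$. Indeed, this is clear for $f\in\mathscr C^\infty(\overline\Omega)$, and the composition operators are uniformly bounded. The convergence is uniform if $f$ is continuous on $\overline\Omega$.

Fix $t$ and apply Proposition~\ref{propo} with $U\supset\Phi_t(\overline\Omega)$. The piecewise affine mappings $g_k\circ\Phi_t$ converge to $f\circ\Phi_t$, and Lemma~\ref{smooth} makes them smooth. This proves (iii)$\Rightarrow$(i) in Theorem~\ref{All} and, by Lemma~\ref{loops}(a), all of Theorem~\ref{Main}. The implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii) follows from Lemma~\ref{loops}.

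The proof of the proposition takes five steps.

\medskip
\textbf{Step I.} (\textit{Choice of a grid}).
For small $\delta>0$ and $a\in[0,\delta)^2$, let $\mathcal Q$ be the family of closed squares of the grid $a+\delta\mathbb Z^2$ that meet $\overline U$. Let $P$ be their union and $\mathcal G$ the union of their sides. Write $\mathbf f=(f,Df)$ and
\[
E(a)=\sum_{Q\in\mathcal Q}\iint_Q\frac1{4\delta}\int_{\partial Q}|\mathbf f(\zeta)-\mathbf f(z)|^p\,|d\zeta|\,dx\,dy .
\]
Fix $U'$ with $U\Subset U'\Subset\Omega$. By Fubini's theorem the mean of $E(a)$ over $a$ is at most
\[
\sup_{|h|\le2\delta}\iint_{U'}|\mathbf f(z+h)-\mathbf f(z)|^p\,dx\,dy,
\]
which tends to zero with $\delta$. Hence we can choose $a=a(\delta)$ so that $E(a)\to0$ and the following hold. The trace of $f$ on $\mathcal G$ is continuous. It is absolutely continuous on each side, with derivative $f_x$ or $f_y$. Every loop $f|_{\partial Q}$, $Q\in\mathcal Q$, is positive. If $p\ge2$ and $J_f=0$, we also require that these loops have zero winding numbers, as Lemma~\ref{loops}(a) allows.

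We regard a family of numbers $u_Q$, $Q\in\mathcal Q$, as a step function on $P$. We write $u_Q\rightsquigarrow u$ if its distance to $u$ in $L^p(P)$ tends to zero with $\delta$. Let $[\,\cdot\,]_e$ denote the mean over a side $e$. If $e$ is the bottom side of $Q$, Jensen's inequality and $E(a)\to0$ give
\begin{equation}\label{means}
[f]_e\rightsquigarrow f,\qquad\big|[f_x]_e\big|\rightsquigarrow|f_x|,\qquad\big[|f_x|\big]_e\rightsquigarrow|f_x| .
\end{equation}
The same holds for the top side, and for the left and right sides with $f_y$ in place of $f_x$.

\medskip
\textbf{Step II.} (\textit{A piecewise affine model}).
We construct a mapping with nonnegative Jacobian that is well behaved on $\mathcal G$. Its energy inside the squares is not controlled.

\begin{lemma}\label{model}
For every $\varepsilon>0$ there is a piecewise affine $F\colon P\to\C$ with $J_F\ge0$ such that $|F-f|\le\varepsilon$ at the corners of the squares, $F$ has constant speed on each side $e$, and
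\begin{equation}\label{len}
\length F|_e\le\length f|_e+\varepsilon .
\end{equation}
If all the loops $f|_{\partial Q}$ have zero winding numbers, then $J_F=0$.
\end{lemma}

\begin{proof}
Let $0<\eta<1$. We first move most of $f(\mathcal G)$ onto finitely many lines. Let $\mu$ be the image under $f$ of the measure $|f'|\,ds$ on $\mathcal G$, where $f'$ is the tangential derivative. By the area formula, $\mu$ vanishes on sets of zero length. Up to such a set, the rectifiable set $f(\mathcal G)$ is covered by countably many $\mathscr C^1$ graphs over the coordinate axes. So there are disjoint compact sets $K_1,\dots,K_m$, each contained in one such graph, with $\mu(\C\setminus\bigcup K_j)<\eta$. Choose $\chi_j\in\mathscr C_0^\infty(\C)$ with disjoint supports and $\chi_j=1$ on $K_j$.

Suppose that $K_j$ lies in the graph $y=h_j(x)$. On an interval containing the projection of the support of $\chi_j$, approximate $h_j$ in $\W^{1,\infty}$ by a piecewise affine function $\tilde h_j$ with rational coefficients. On that support put
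\[
\psi(x,y)=\big(x,\;y+\chi_j(x,y)(\tilde h_j(x)-h_j(x))\big).
\]
Exchange the coordinates for graphs over the $y$-axis, and let $\psi=\mathrm{id}$ elsewhere. If the approximations are close enough, both the supremum and the Lipschitz constant of $\psi-\mathrm{id}$ are at most $\eta$. Then $\psi$ is an orientation preserving homeomorphism, and it maps $\bigcup K_j$ into a finite union $\Lambda$ of lines given by equations with integer coefficients.

Put $\gamma=\psi\circ f$ on $\mathcal G$. The loops $\gamma|_{\partial Q}$ are positive. The image $\nu$ of $|\gamma'|\,ds$ under $\gamma$ satisfies
\begin{equation}\label{off}
\nu(\C\setminus\Lambda)\le2\eta .
\end{equation}

Next we project onto a finite graph. Take a square $\Sigma$ with integer corners whose interior contains $\gamma(\mathcal G)$. Let $r$ be the reciprocal of a large integer. The lines of $\Lambda$ and the lines $x\in r\mathbb Z$, $y\in r\mathbb Z$ cut $\Sigma$ into convex \emph{tiles}. Let $\Gamma$ be the union of their boundaries.

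For a tile $T$, let $D_T$ be the disc concentric with a largest inscribed disc and of half its radius. For $z\in D_T$, the radial projection $T\setminus\{z\}\to\partial T$ has pointwise Lipschitz constant at most $c\diam T/|w-z|$ at $w$, where $c$ depends only on the shape of $T$. Average over $z\in D_T$. Since $\gamma(\mathcal G)$ has zero area, we find $z_T\in D_T\setminus\gamma(\mathcal G)$ for which the $\nu$-integral of this Lipschitz constant over $\inter T$ is at most $c(T)\,\nu(\inter T)$. Here $c(T)$ depends only on the similarity class of $T$.

A tile that is a whole grid square has $c(T)=c_0$, an absolute constant. The other tiles lie in the $2r$-neighborhood $\Lambda_{2r}$ of $\Lambda$, and they belong to finitely many similarity classes, independently of $r$. Indeed, rescale a grid square to $[0,1]^2$. The lines of $\Lambda$ then have equations with the same coefficients of $x$ and $y$ and with integer constant terms, and only finitely many such lines meet $[0,1]^2$. So these tiles have $c(T)\le c_\Lambda$.

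Let $Z$ be the set of the points $z_T$, and $\rho\colon\Sigma\setminus Z\to\Gamma$ the retraction formed by the radial projections. The path $\rho\circ\gamma$ is absolutely continuous, and it has the same derivative as $\gamma$ almost everywhere on $\gamma^{-1}(\Gamma)$. By~\eqref{off},
\[
\length(\rho\circ\gamma)|_e\le(1+\eta)\length f|_e+2c_0\eta+c_\Lambda\,\nu(\Lambda_{2r}\setminus\Lambda),
\]
and $|\rho\circ\gamma-f|\le\eta+2r$. The term with $c_\Lambda$ tends to zero with $r$. We choose first $\eta$ and then $r$ so small that all these errors are below $\varepsilon$. On each side $e$, let $F$ be the shortest path in $\Gamma$ homotopic to $(\rho\circ\gamma)|_e$ with fixed endpoints, parametrized at constant speed. It is polygonal and satisfies~\eqref{len}.

It remains to fill in a square $Q$. The loop $F|_{\partial Q}$ is homotopic to $\gamma|_{\partial Q}$ in $\C\setminus Z$, so it has an extension~\eqref{holes} with square holes $D_j$. Compose this extension with the nearest point projection onto $\Sigma$ and then with $\rho$. We obtain an extension with values in $\Gamma$. After a homotopy near the holes, it maps each $\partial D_j$ onto the boundary of a tile by an orientation preserving piecewise affine homeomorphism. By (P2) we may take it piecewise affine. Its Jacobian vanishes, since its values lie in $\Gamma$. Finally, map each $D_j$ onto its tile by coning from interior points. The Jacobian is positive there. If the winding numbers vanish, there are no holes.
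\end{proof}

\textbf{Step III.} (\textit{Unfolding the image}).

\begin{lemma}\label{unfold}
Let $R$ be a closed rectangle with sides parallel to the axes, and let $F\colon R\to\C$ be piecewise affine with $J_F\ge0$. Then $F=\pi\circ\varphi$, where $\varphi$ is a simplicial map of $R$ onto a finite $\mathrm{CAT}(0)$ complex $X$, and $\pi\colon X\to\C$ is isometric on each cell. Moreover:
\begin{enumerate}[(i)]
\item an edge of $X$ has at most one triangle of $X$ on each side, the sides being determined by $\pi$;
\item if an edge on the bottom of $R$, directed from left to right, is mapped onto an edge of $X$, then the latter has no triangle on its right; for an edge on the top of $R$, it has no triangle on its left;
\item if $J_F=0$, then $X$ has no triangles.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P1) we may assume that $F$ is simplicial. Consider the equivalence relation on the simplices of $R$ generated by the rule that $s\sim s'$ if $s$ is a face of $s'$ and $F(s)=F(s')$. There are three kinds of classes: single regular triangles, chains~\eqref{chain}, and components of preimages of vertices. For each class $c$ take a copy of the simplex $F(c)$. Attach its face $\tau$ to the copy belonging to the class of $s\cap F^{-1}(\tau)$, where $s\in c$. That class does not depend on the choice of $s$. This defines a complex $X$ and maps $\varphi$, $\pi$ with $F=\pi\circ\varphi$.

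The triangles of $X$ containing an edge $c$ are the regular triangles adjacent to the chain $c$. So (i) follows from the description of the ends of a chain in \S\ref{PL}. A bottom edge of $R$ has the exterior on its right and is therefore the first edge of its chain. Likewise a top edge is the last one. This gives (ii), and (iii) is clear.

Every edge of $X$ is the image of an edge of $R$, and the preimage of every vertex of $X$ is a connected subcomplex. Hence every edge loop in $X$ is, up to pauses, the image of a loop in $R$. Since $R$ is simply connected, so is $X$.

By (i), $\pi$ maps an injective loop in the link of a vertex to the unit circle of directions by a local isometry. The length of such a loop is thus a positive multiple of $2\pi$. By \S\ref{CAT}, $X$ is a $\mathrm{CAT}(0)$ space.
\end{proof}

The map $\pi$ is $1$-Lipschitz and preserves the lengths of polygonal paths. By (i), each point of $X$ other than a vertex has a neighborhood that $\pi$ maps isometrically onto a disc, a half-disc or an interval. Consequently the image of a geodesic is a polygonal line that can bend only where the geodesic passes through a vertex.

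\medskip
\textbf{Step IV.} (\textit{Geodesic replacement}).
Keep the notation of Lemma~\ref{unfold}, with $R=[x',x'']\times[0,\delta]$. Put
\[
\alpha(t)=\varphi(t,0),\quad\beta(t)=\varphi(t,\delta),\quad A=\pi\circ\alpha,\quad B=\pi\circ\beta,\quad d(t)=\dist(\alpha(t),\beta(t)).
\]

\begin{lemma}\label{ruled}
There is a piecewise affine $G\colon R\to\C$ with $J_G\ge0$ that agrees with $F$ on the top and bottom of $R$ and has the following property. Any given finite partition of $[x',x'']$ can be refined, and $G$ chosen, so that over each interval $[t_0,t_1]$ of the refinement $A$ and $B$ are affine and
\begin{equation}\label{bounds}
|G_x|\le L:=\max(|A'|,|B'|),\qquad|G_y|\le\delta^{-1}\max(d(t_0),d(t_1)).
\end{equation}
If $J_F=0$, then $J_G=0$.
\end{lemma}

\begin{proof}
Let $\sigma_t\colon[0,\delta]\to X$ be the geodesic of constant speed from $\alpha(t)$ to $\beta(t)$. Refine the partition so that, inside each interval, each of $\alpha$ and $\beta$ either rests at a vertex or moves with constant velocity within an open edge.

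Each closed cell of $X$ is convex, because $\pi$ is $1$-Lipschitz and isometric on it. So a geodesic runs through a sequence of distinct cells, and there are finitely many such sequences. The distance between two points is the least length of a broken line that follows one of these sequences. By the Tarski--Seidenberg theorem~\cite[Chapter 2]{BCR}, it is a semialgebraic function on the product of any two cells. A vertex $v$ lies on $\sigma_t$ exactly when
\[
\dist(\alpha(t),v)+\dist(v,\beta(t))=d(t),
\]
so the set of such $t$ is a finite union of points and intervals.

After a further refinement, the vertices $v_1,\dots,v_m$ on $\sigma_t$ are the same for all $t$ inside a given interval $[t_0,t_1]$. By continuity of their distances from $\alpha(t)$, so is their order. Put $w_i=\pi(v_i)$. For $t_0<t<t_1$, and by continuity for $t=t_0,t_1$, the path $\pi\circ\sigma_t$ is the polygonal line with nodes
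\[
A(t),\;w_1,\dots,w_m,\;B(t).
\]
Let $\xi(t)$ be the vector from its first node to its second, and $\tilde\xi(t)$ the vector from its next to last node to its last. We claim that
\begin{equation}\label{signs}
\det(A',\xi(t))\ge0,\qquad\det(B',\tilde\xi(t))\ge0\qquad(t_0\le t\le t_1).
\end{equation}
Suppose $t_0<t<t_1$ and $A'\ne0$. By Lemma~\ref{unfold}(ii), $\alpha(t)$ lies inside an edge with no triangle on its right. So the geodesic leaves along that edge or to its left, which is the first inequality. Similarly, it arrives at $\beta(t)$ along the edge or from its right, which is the second. The endpoints follow by continuity. If $J_F=0$, there are no triangles and both determinants vanish.

At each point $t$ of the partition define $G(t,y)=\pi(\sigma_t(y))$. On the top and bottom of $R$ let $G=F$. We extend $G$ to the strip $S=[t_0,t_1]\times[0,\delta]$ in two cases.

\textit{\textbf{Case 1.}} $m=0$. Here $G$ is affine on each side of $S$. Cut $S$ along the diagonal from $(t_1,0)$ to $(t_0,\delta)$ and extend affinely. The pair $(G_x,G_y)$ equals $(A',\xi(t_0)/\delta)$ on one triangle and $(B',\tilde\xi(t_1)/\delta)$ on the other. So~\eqref{bounds} holds, and $J_G\ge0$ by~\eqref{signs}.

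\textit{\textbf{Case 2.}} $m\ge1$. Put $\ell_i(t)=\dist(\alpha(t),v_i)$ and $\ell_i^*(t)=\dist(v_i,\beta(t))$. These functions are $L$-Lipschitz and their sum is $d(t)$. For $k=0,1$ the geodesic $\sigma_{t_k}$ reaches $v_i$ at the height
\[
y_i^k=\delta\,\ell_i(t_k)/d(t_k).
\]
If $d(t_k)=0$, then $m=1$, and we let $y_1^k$ be the height at the other end of the strip. If $d$ vanishes at both ends, we let $y_1^0=y_1^1=\delta/2$.

Join $(t_0,y_i^0)$ to $(t_1,y_i^1)$ by a segment and put $G=w_i$ on it. These segments cut $S$ into trapezoids with vertical bases, possibly degenerate, and $G$ is affine on each of their sides. Cut each trapezoid by a diagonal, discard triangles of zero area, and extend $G$ affinely. Each triangle has a vertical side on one of the lines $x=t_k$, so that $|G_y|=d(t_k)/\delta$. It also has a side that is the bottom of $S$, the top of $S$, or one of the new segments.

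If that side is the bottom, we argue as follows in the lowest trapezoid: $G_x=A'$ and $G_y$ is a nonnegative multiple of $\xi(t_k)$, so $J_G\ge0$ by~\eqref{signs}. The top side of the highest trapezoid is treated in the same way.

In every other triangle $G$ is constant along the $i$-th segment, for some $i$. Then $J_G=0$ and $G_x=-\kappa G_y$, where $\kappa$ is the slope of the segment. If $d$ vanishes at $t_0$ or $t_1$, then $\kappa=0$. Otherwise
\[
y_i^1-y_i^0=\delta\,\frac{\big(\ell_i(t_1)-\ell_i(t_0)\big)\,\ell_i^*(t_0)-\ell_i(t_0)\,\big(\ell_i^*(t_1)-\ell_i^*(t_0)\big)}{d(t_0)\,d(t_1)} .
\]
The numerator is at most $L(t_1-t_0)\,d(t_0)$ in absolute value. Hence $|\kappa|\le\delta L/d(t_1)$, and by symmetry $|\kappa|\le\delta L/d(t_0)$. It follows that $|G_x|\le L$, which proves~\eqref{bounds}.

In both cases $J_G=0$ if the determinants in~\eqref{signs} vanish.
\end{proof}

\textbf{Step V.} (\textit{Strong convergence}).
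Take $F$ from Lemma~\ref{model} with $\varepsilon=\delta^2$. Split $P$ into maximal horizontal rows of squares. Apply Lemma~\ref{ruled} to each row, starting from the partition given by the grid. Different rows meet only along horizontal sides or at corners, where the new maps equal $F$. So we obtain a piecewise affine mapping $g=g^\delta\colon P\to\C$ with $J_g\ge0$. If $p\ge2$ and $J_f=0$, then $J_g=0$.

For $Q\in\mathcal Q$, let $a_1,a_2$ be the lengths of $F$ on the bottom and top sides. Let $c_1,c_2$ be the distances between the endpoints of these two paths in $\C$. Let $b$ be the larger of the lengths of $F$ on the vertical sides. By Lemma~\ref{model}, for the corresponding horizontal side $e$,
\[
\big|[f_x]_e\big|-2\delta\le\frac{c_j}\delta\le\frac{a_j}\delta\le\big[|f_x|\big]_e+\delta ,
\]
and the lengths on the vertical sides obey the same bounds with $f_y$. Therefore~\eqref{means} gives
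\begin{equation}\label{abc}
a_j/\delta\rightsquigarrow|f_x|,\qquad c_j/\delta\rightsquigarrow|f_x|,\qquad b/\delta\rightsquigarrow|f_y| .
\end{equation}

Now lift the four sides of $Q$ by $\varphi$ to the complex of its row. The lifts have the same lengths, the horizontal ones have constant speed, and the distances between endpoints can only increase. Lemma~\ref{width} and~\eqref{bounds} show that on $Q$
\begin{align*}
|g_x|&\le M_Q:=\delta^{-1}\max(a_1,a_2),\\
|g_y|&\le N_Q:=\delta^{-1}\Big(b+\tfrac12\sqrt{a_1^2-c_1^2}+\tfrac12\sqrt{a_2^2-c_2^2}\Big).
\end{align*}
By~\eqref{abc} and H\"older's inequality, $\delta^{-1}\sqrt{(a_j-c_j)(a_j+c_j)}\rightsquigarrow0$. Thus
\[
M_Q\rightsquigarrow|f_x|,\qquad N_Q\rightsquigarrow|f_y| .
\]

Let $z_Q$ be the lower left corner of $Q$ and $e$ its bottom side. Then
\begin{equation}\label{sup}
|g-f(z_Q)|\le\delta(M_Q+N_Q)+\delta^2\quad\text{on }Q,
\end{equation}
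while $|f(z_Q)-[f]_e|\le\delta\,[|f_x|]_e$. Together with~\eqref{means}, this shows that $g^\delta\to f$ in $L^p(U)$. By Lemma~\ref{strong}, $g^\delta\to f$ in $\W^{1,p}(U)$.

Finally, let $p\ge2$. The number $\delta(M_Q+N_Q)$ is the $L^2(Q)$-norm of a step function whose distance to $|f_x|+|f_y|$ in $L^2(P)$ tends to zero. So it tends to zero uniformly in $Q$. If $f$ is continuous, \eqref{sup} gives uniform convergence on $\overline U$. This proves Proposition~\ref{propo}, and with it Theorems~\ref{Main} and~\ref{All}. \qed

\section{Proof of Theorem \ref{Strict}}

A piecewise affine mapping with positive Jacobian on every triangle is open, so its coordinates are monotone in the sense of Lebesgue. By the Courant--Lebesgue lemma, a family of such functions that is bounded in $\W^{1,2}$ is locally equicontinuous. Monotonicity passes to locally uniform limits, and the inequality $J\ge0$ passes to strong limits. This proves necessity.

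For sufficiency, take $\Phi_t$ as in~\eqref{push}. Since $\Omega$ is simply connected, there is a closed polygonal Jordan domain $P\subset\Omega$ whose interior contains $\Phi_t(\overline\Omega)$. As before, it is enough to approximate $f$ in $\W^{1,p}(\inter P)$. Proposition~\ref{propo} gives piecewise affine mappings $g_k$ on $P$, with $J_{g_k}\ge0$, that converge to $f$ uniformly and in $\W^{1,p}$. By (P1) we may take each of them simplicial. A component of the preimage of a vertex will be called a \emph{fiber}. Each fiber is a full subcomplex.

\medskip
\textbf{Step I.} (\textit{Filling the holes of the fibers}).
For a fiber $K$ of $g_k$, let $\widehat K\subset P$ be the union of $K$ and the bounded components of $\C\setminus K$. These sets are subcomplexes, and any two of them are disjoint or nested. Put $\tilde g_k=g_k(K)$ on each maximal $\widehat K$, and $\tilde g_k=g_k$ elsewhere. The new map is simplicial, and its fibers are the maximal sets $\widehat K$. On each triangle $D\tilde g_k$ is either $Dg_k$ or zero.

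Let $H$ be a bounded component of $\C\setminus K$. On $\partial H\subset K$ we have $|f-g_k(K)|\le\|f-g_k\|_\infty$. Since the coordinates of $f$ are monotone, it follows that $\|f-\tilde g_k\|_\infty\le2\|f-g_k\|_\infty$. By Lemma~\ref{strong}, $\tilde g_k\to f$ in $\W^{1,p}$.

It thus suffices to approximate a single simplicial map $g\colon P\to\C$ with $J_g\ge0$ whose fibers do not separate the plane.

\medskip
\textbf{Step II.} (\textit{Thickening the fibers}).
Let $0<\theta<1/3$, and let $V_K$ be the neighborhood of the fiber $K$ given by (P4). These sets are pairwise disjoint. Each is a closed polygonal Jordan domain, because $K$ is connected and does not separate the plane. After their removal, what remains of a regular triangle is a hexagon. What remains of a flat triangle is a trapezoid whose two parallel sides lie on boundaries $\partial V_K$. Nothing remains of the other triangles.

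No chain of $g$ is closed. Otherwise its trapezoids would form an annulus whose outer boundary is a Jordan curve contained in some $\partial V_K$. That $V_K$ would then contain the annulus, which is impossible.

Cut each trapezoid by a diagonal, and cut each hexagon into six triangles from the barycenter of its regular triangle. Define $g^\theta$ to be $g(K)$ on $V_K$, to equal $g$ at these barycenters, and to be affine on the new triangles. These triangles are of two types.
\begin{enumerate}[(1)]
\item Triangles spanned by a barycenter and the middle part of an old edge. On them $J_{g^\theta}>0$.
\item Triangles with a side $[z_1,z_2]$ on some $\partial V_K$, directed along $\partial V_K$. The third vertex is mapped to $g(K)+ru$, where $r>0$ and $|u|=1$. Here $u$ is the direction of an edge of the target in the case of a trapezoid, and of a median in the case of a hexagon.
\end{enumerate}
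In a triangle of type (2), the distance from the third vertex to the line through $z_1,z_2$ stays bounded below as $\theta\to0$. Hence $Dg^\theta$ stays bounded. Also $g^\theta\to g$ uniformly and $Dg^\theta\to Dg$ almost everywhere. So $g^\theta\to g$ in $\W^{1,p}$, and we may fix $\theta$.

\medskip
\textbf{Step III.} (\textit{Adding a small increasing term}).
We construct a piecewise affine $W\colon P\to\C$ such that $g^\theta+\varepsilon W$ has positive Jacobian for all small $\varepsilon>0$.

Let $K$ be a fiber. Consider a chain~\eqref{chain} that issues from $K$, lying over an edge directed away from $g(K)$ with unit direction $u$. The curve $\partial V_K$ meets $e_0,\dots,e_n$ in this order. At the point where it meets $e_j$, put
\[
W=u\,\big(1+i\omega(2j-n)\big),
\]
where $\omega>0$ is small. This is unambiguous because no chain is closed. Put $W=0$ at the barycenters, and extend $W$ affinely to the triangles of types (1) and (2). For each triangle of type (2) we claim that
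\begin{equation}\label{two}
\det\big(W(z_1),W(z_2)\big)>0,\qquad\det\big(u,\,W(z_2)-W(z_1)\big)>0 .
\end{equation}
In a trapezoid both determinants equal $2\omega$. In a hexagon, $W(z_1)$ and $W(z_2)$ tend as $\omega\to0$ to the unit directions $u_1,u_2$ of the two sides of the image triangle at $g(K)$. Since $g$ preserves the orientation of that triangle, $\det(u_1,u_2)>0$. The direction $u$ of the median lies strictly between $u_1$ and $u_2$, so
\[
\det(u,u_2-u_1)=\det(u,u_2)+\det(u_1,u)>0 .
\]
Thus~\eqref{two} holds for small $\omega$.

The rest of $\partial V_K$ consists of arcs of $\partial P$. On each such arc let $W$ trace a polygonal path of strictly increasing argument in $\C\setminus\{0\}$ between the values already given at its ends. If $\partial V_K=\partial P$, let $W$ go once around the origin in this way. By the first inequality in~\eqref{two}, the argument of $W$ now increases strictly along all of $\partial V_K$. Using (P3), identify $V_K$ with a square centered at the origin, preserving orientation. Extend $W$ to this square as a positively homogeneous map of degree one. The extension is piecewise affine, and $J_W>0$ on $V_K$.

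Consider $g^\theta+\varepsilon W$. On $V_K$ its Jacobian is $\varepsilon^2J_W>0$. On the triangles of type (1) the Jacobian is positive for small $\varepsilon$. A triangle of type (2) lies to the right of $[z_1,z_2]$, so there the Jacobian has the sign of
\[
\det\big(ru+O(\varepsilon),\;\varepsilon(W(z_2)-W(z_1))\big)=\varepsilon r\det\big(u,\,W(z_2)-W(z_1)\big)+O(\varepsilon^2).
\]
By~\eqref{two} this is positive for small $\varepsilon$. There are finitely many triangles, and $g^\theta+\varepsilon W\to g^\theta$ in $\W^{1,p}$ as $\varepsilon\to0$. Theorem~\ref{Strict} follows. \qed

\end{document}
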